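\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\range}{\operatorname{range}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Universal Aronszajn and Kurepa Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, from the consistency of $\ZFC$ alone, that there can be an Aronszajn tree which contains an isomorphic copy of every Aronszajn tree. This answers the $\aleph_1$ case of a question of Ben-Neria, Kivim\"aki, Magidor and V\"a\"an\"anen, which was open even for strictly increasing maps. The same method gives a Kurepa tree which contains a copy of every $\omega_1$-tree. We also show that the embeddings cannot be required to preserve levels, and that $\CH$ rules out a universal $\aleph_2$-Aronszajn tree.
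\end{abstract}

\maketitle

\section{Introduction}

If one is willing to discard the levels outside a club, the comparison of $\omega_1$-trees can be very simple.

\begin{thm}\cite{AS85}
Under $\mathrm{PFA}$, any two normal Aronszajn trees have isomorphic restrictions to some club of levels.
\end{thm}

Lamei Ramandi \cite{LR} brought this line of work to Kurepa trees, by forcing a Kurepa tree which is minimal with respect to club embeddings. His guiding example was $2^{<\omega}$, which is minimal among countable non-atomic trees. That tree is also universal: it contains a copy of every countable tree of height $\omega$. We ask whether an $\omega_1$-tree can be universal in the same sense, with no part of the embedded tree discarded.

A map $f$ between trees is a \emph{weak embedding} if $s<t$ implies $f(s)<f(t)$, and an \emph{embedding} if $s\leq t$ is equivalent to $f(s)\leq f(t)$. The search for universal trees without uncountable branches goes back to Mekler and V\"a\"an\"anen \cite{MV}. For Aronszajn trees the known results are negative. No Aronszajn tree is universal for weak embeddings if $\V=\mathbf{L}$ \cite{TV}, and Todorcevic \cite{Lip} proved the same from $\mathrm{MA}_{\aleph_1}$. D\v{z}amonja and Shelah \cite{DS} extended the latter result to \emph{wide} Aronszajn trees, whose levels may have size $\aleph_1$. Starting with a weakly compact cardinal, Ben-Neria, Kivim\"aki, Magidor and V\"a\"an\"anen \cite{BKMV} forced a universal wide $\aleph_2$-Aronszajn tree, and Kivim\"aki \cite{Kiv} did the same at $\aleph_1$. Problem 2 of \cite[Section 7]{BKMV} asks whether an ordinary Aronszajn tree can be universal. We show that it can.

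\begin{thm}\label{main}
It is consistent relative to $\ZFC$ that there is an Aronszajn tree $T$ into which every Aronszajn tree embeds. In fact, every Aronszajn tree is isomorphic to a downward closed subtree of $T\res C$ for some club $C\subset\omega_1$.
\end{thm}

On the fixed points of the enumeration of $C$, such an isomorphism preserves levels. So $T$ is universal for embeddings, weak embeddings and club embeddings at once. A change in the bookkeeping gives a second model, containing a counterpart to the minimal tree of \cite{LR}.

\begin{thm}\label{kurepa}
It is consistent relative to $\ZFC$ that there is a Kurepa tree $T$ such that every $\omega_1$-tree is isomorphic to a downward closed subtree of $T\res C$ for some club $C\subset\omega_1$.
\end{thm}

Neither theorem can hold with $C=\omega_1$, by Proposition \ref{levels}.

The tree $T$ will be a union of $\aleph_2$ mutually free Suslin subtrees. Each stage of an iteration embeds a tree $S$ into one of them, $U$, and keeps the unused ones free. The difficulty is that $S$ may be built from $U$. If a generic branch $c$ of $U$ determines a branch $b$ of $S$, then sending $b$ to $c$ can require $c$ to predict its own values. To exclude such cycles we need to know which nodes of $U$ a node of $S$ depends on. This information is relative to a countable elementary submodel, and different models may disagree. We first force a continuous function which reconciles them. With this function in hand, the embedding can be added by finite conditions.

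Several ingredients come from earlier work. Reserving a separate part of the universal object for each stage is an idea from Shelah's work on universal graphs \cite{ShGraph}. Making the image of a node generic over that node is central to \cite{BKMV,Kiv}, where the target has large levels. Our first forcing is modeled on Moore's forcing for set mapping reflection \cite{MRP}. The second is related to the isomorphism forcing of \cite{AS85} and to Baumgartner's forcing for adding a club with finite conditions \cite{Baum}.

Section \ref{free section} develops the notion of dependence and collects the iteration theorems. Section \ref{support section} adds the continuous function. Section \ref{embedding section} adds the embeddings and proves Theorems \ref{main} and \ref{kurepa}. The negative results are in Section \ref{remarks}.

Unless we say otherwise, a tree is a downward closed subset of $\omega^{<\omega_1}$, ordered by $\subset$. An \emph{$\omega_1$-tree} has height $\omega_1$ and countable levels. Up to isomorphism, this covers the abstract $\omega_1$-trees with a root and unique limits. Any other $\omega_1$-tree embeds into one of these by inserting nodes, and this creates no cofinal branch. We write $|s|$ for the height of $s$, $s\wedge t$ for the longest common initial segment of $s$ and $t$, $T_\alpha$ for the $\alpha$th level, and $T\res C$ for $\bigcup_{\alpha\in C}T_\alpha$. Cofinal branches are identified with elements of $\omega^{\omega_1}$. An $\omega_1$-tree is \emph{Aronszajn} if it has none, and \emph{Kurepa} if it has at least $\aleph_2$. It is \emph{normal} if each node has infinitely many immediate successors and has extensions at all higher levels.

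A \emph{suitable} model is a countable $M\prec H_\theta$ containing the objects under discussion, where $\theta$ is a sufficiently large regular cardinal. We put $\delta_M=M\cap\omega_1$. In a poset, $q\leq p$ means that $q$ is stronger. When we force with a tree, the higher nodes are stronger.

\section{Free Families, Iteration and Chain Condition}\label{free section}

Let $\cT=\langle T^\zeta:\zeta\in J\rangle$ be a family of normal $\omega_1$-trees, with $J\subset\omega_2$. The trees may overlap, so we work with \emph{points}, which are pairs $(\zeta,t)$ with $t\in T^\zeta$. Heights and restrictions of points refer to the second coordinate. A \emph{tuple} is a finite set of points of the same height. We allow an empty tuple at each height.

If $F$ is a tuple of height $\beta$, the \emph{derived tree} $R_F$ consists of the tuples $A$ of height at least $\beta$ such that restriction to $\beta$ is a bijection from $A$ onto $F$. It is ordered by extension. As a forcing, $R_F$ is dense in the product of the cones above the points of $F$, and it is trivial if $F$ is empty. We regard a generic filter as a sequence of branches $c=\langle c_x:x\in F\rangle$, and write $c\res\eps$ for its tuple of height $\eps$.

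\begin{defn}
The family $\cT$ is \emph{free} if $R_F$ is Suslin for every nonempty tuple $F$.
\end{defn}

Fix a free family $\cT$. A \emph{model} will mean a countable elementary submodel of some $H_\theta$, with $\theta\geq\omega_3$ regular, which contains $\cT$ and the trees under discussion. Since maximal antichains of a derived tree are countable, we have the following.

\begin{fact}\label{generic}
Let $M$ be a model, let $R\in M$ be a derived tree, and let $A\in R$ have height $\delta_M$. If $D\in M$ is dense in $R$ above a proper restriction of $A$, then $D$ contains a proper restriction of $A$. In particular, $A$ decides $\dot b\res\delta_M$ whenever $\dot b\in M$ is an $R$-name for a cofinal branch of an $\omega_1$-tree.
\end{fact}

\begin{defn}
Let $S$ be an $\omega_1$-tree. A \emph{branch name} for $S$ is a pair $(F,\dot b)$, where $\dot b$ is a nice $R_F$-name for a cofinal branch of $S$. It is \emph{exact} if $R_F$ forces that $\dot b\notin\V[\dot c_x:x\in F']$ for every $F'\subsetneq F$.

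Let $M$ be a model, $s\in S_{\delta_M}$, and $A$ a tuple of height $\delta_M$. We say $A$ \emph{computes $s$ over $M$} if there is a branch name $(F,\dot b)\in M$ with $A\in R_F$ and $A\Vdash\dot b\res\delta_M=s$. If the name can be chosen exact, $A$ is a \emph{support of $s$ over $M$}.
\end{defn}

\begin{lem}\label{supports}
Let $M$ be a model and $s\in S_{\delta_M}$.
\begin{enumerate}
\item If $A$ computes $s$ over $M$, then some subset of $A$ is a support of $s$ over $M$.
\item There is at most one support of $s$ over $M$.
\item Suppose the exact name $(F,\dot b)$ shows that $A$ is the support of $s$ over $M$. If $N$ is a model containing $(F,\dot b)$ and $\delta_N\leq\delta_M$, then $A\res\delta_N$ is the support of $s\res\delta_N$ over $N$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may assume that no proper subset of $A$ computes $s$. Let $(F,\dot b)$ show that $A$ does. Densely many conditions in $R_F$ either force $\dot b$ to equal a specific $R_{F'}$-name with $F'\subsetneq F$, or force that it equals no such name. By Fact \ref{generic}, some $A\res\beta\in M$ is such a condition. In the first case the name can be found in $M$, and a proper subset of $A$ computes $s$. So the second case holds, and $\dot b$ gives an exact name over $A\res\beta$.

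For (2), let $A,A'$ be supports, with exact names $\dot b,\dot b'\in M$. For large $\beta<\delta_M$, the tuple $A\cup A'$ lies in the tree derived from $(A\cup A')\res\beta$, and we can regard $\dot b,\dot b'$ as names for this tree. Since $A\cup A'$ forces them to agree below $\delta_M$, Fact \ref{generic} shows that it forces them to be equal. Their common value lies in the extension by the branches through $A$, and in the extension by the branches through $A'$. By the product lemma, it lies in the extension by the branches through $A\cap A'$. Exactness gives $A=A\cap A'=A'$.

For (3), $A\res\delta_N$ decides $\dot b\res\delta_N$ by Fact \ref{generic}, and the value must be $s\res\delta_N$.
\end{proof}

Nodes which are not computed by $A$ can be avoided in a reflection argument, as if they came from Aronszajn trees.

\begin{lem}\label{avoid}
Let $M$ be suitable, let $R\in M$ be a derived tree, and let $A\in R$ have height $\delta=\delta_M$. For $k<m$, let $S^k\in M$ be an $\omega_1$-tree, and let $s_k\in S^k_\delta$ be a node which $A$ does not compute over $M$. Suppose $\cX\in M$ is a set of sequences in $R\times\prod_{k<m}S^k$, each having all its entries at one height, and $(A,s_0,\dots,s_{m-1})\in\cX$.

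Then there are $\gamma<\delta$ and $x_k\in S^k\cap M$ incomparable with $s_k$ such that, for every $v\in R$ extending $A\res\gamma$, there are members of $\cX$ of arbitrarily large height which extend $(v,x_0,\dots,x_{m-1})$ coordinatewise.
\end{lem}

\begin{proof}
Let $c$ be $R$-generic and pass through $A$. Then $M[c]\cap\omega_1=\delta$. Let $X\in M[c]$ be the set of all $\bar x$ in the levelwise product of the $S^k$ which have extensions $\bar x'$ of arbitrarily large height $\eps$ with $(c\res\eps,\bar x')\in\cX$. Since $\cX$ has a member of height $\delta$ along $c$, elementarity shows that the sequence of roots is in $X$. Since levels are countable, each member of $X$ has extensions in $X$ at all greater heights.

Let $\bar x\in X\cap M$ and $k<m$. Suppose that the $k$th entry of every extension of $\bar x$ in $X\cap M$ is below $s_k$. By elementarity, the $k$th entries of all extensions of $\bar x$ in $X$ form a chain. This gives a cofinal branch in $M[c]$ through $s_k$, so $A$ computes $s_k$, a contradiction. Hence in $m$ steps we find $\bar x\in X\cap M$ with each $x_k$ incomparable with $s_k$. Choose $\gamma<\delta$ such that $A\res\gamma$ forces $\bar x\in\dot X$.
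\end{proof}

We turn to iterations. As in \cite{LR}, the chain condition will come from isomorphisms of models.

\begin{defn}
A poset $\cP$ has the \emph{isomorphism property} if the following holds. Whenever $M,M^*$ are suitable for $\cP$, $\pi:M\to M^*$ is an isomorphism fixing $M\cap M^*$ pointwise, and $p\in\cP\cap M$, there is an $(M,\cP)$-generic $q\leq p,\pi(p)$ which forces $\pi[\dot G\cap M]=\dot G\cap M^*$.
\end{defn}

This implies properness and Shelah's $\aleph_2$-properness isomorphism condition. Every proper poset contained in $H_{\omega_1}$ has the isomorphism property, because $\pi$ fixes $M\cap H_{\omega_1}$ pointwise. We use the following published results.

\begin{thm}\label{iteration}
Let $\cP_\lambda$ be a countable support iteration of proper posets, of length $\lambda\leq\omega_2$.
\begin{enumerate}
\item \cite[Chapter III]{PIF} The poset $\cP_\lambda$ is proper.
\item \cite[Chapter VIII, Lemma 2.4]{PIF} If $\CH$ holds and each iterand is forced to have the isomorphism property, then $\cP_\lambda$ has the $\aleph_2$-c.c.
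\item \cite{AS93,Miy} If $R$ is a Suslin tree and each iterand is forced to keep $R$ Suslin, then $\cP_\lambda$ keeps $R$ Suslin.
\end{enumerate}
\end{thm}

The next lemma is also known (see \cite[Chapter III]{PIF}). We recall the argument.

\begin{lem}\label{limit}
Let $\cP_\lambda$ be a countable support iteration of proper posets of limit length. If an $\omega_1$-tree $T$ is forced to be Aronszajn by each $\cP_\alpha$ with $\alpha<\lambda$, then $\cP_\lambda$ forces it to be Aronszajn.
\end{lem}

\begin{proof}
Suppose $p$ forces that $\dot b$ is a cofinal branch. Take a suitable $M$, an increasing sequence $\langle\alpha_n:n<\omega\rangle$ cofinal in $M\cap\lambda$, and a list $\langle y_n:n<\omega\rangle$ of $T_{\delta_M}$. The usual proof of Theorem \ref{iteration}(1), as in \cite[Section 2]{Abr}, builds names for a descending sequence in $\cP_\lambda\cap M$ starting with $p$, and a condition $q$ forcing all its terms into the generic filter. At step $n$ one works in $\V[G_{\alpha_n}]$, and may pass to any extension in $M$ of the current term whose restriction to $\alpha_n$ is in $G_{\alpha_n}$.

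Consider all extensions of the current term with restriction in $G_{\alpha_n}$. The initial segments of $\dot b$ which they force have unbounded heights, so they do not form a chain. By elementarity of $M[G_{\alpha_n}]$, two such extensions in $M$ force incomparable initial segments. Choose one whose segment is not below $y_n$. Then $q$ forces $\dot b\res\delta_M\notin T$, which is absurd.
\end{proof}

\section{Continuous Support Functions}\label{support section}

Fix a free family $\cT$, an index $\eta\in J$ and an $\omega_1$-tree $S$. Let $U=T^\eta$. For a tuple $A$, let $A^U=\{t:(\eta,t)\in A\}$.

\begin{defn}
A \emph{support function} is a partial function $\sigma$ on $S$, with $\sigma(s)\subset U_{|s|}$, which satisfies the following.
\begin{itemize}
\item[(S1)] Suppose $s$ has limit height $\delta$, and $s\res\eps\in\dom(\sigma)$ for cofinally many $\eps<\delta$. Then $s\in\dom(\sigma)$. Moreover, for each $t\in U_\delta$ and all sufficiently large such $\eps$, we have $t\in\sigma(s)$ if and only if $t\res\eps\in\sigma(s\res\eps)$.
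\item[(S2)] If $(F,\dot b)$ is an exact branch name for $S$, then $R_F$ forces that $\sigma(\dot b\res\eps)=(\dot c\res\eps)^U$ for uncountably many $\eps$.
\end{itemize}
\end{defn}

The values of $\sigma$ are allowed to be infinite. The point of the definition is that a single function is correct for all models which contain it.

\begin{lem}\label{correct}
Let $\sigma$ be a support function and let $M$ be suitable, with $\sigma\in M$. If $A$ is the support of $s$ over $M$, then $\sigma(s)=A^U$.
\end{lem}

\begin{proof}
By (S2) and Fact \ref{generic}, $\sigma(s\res\eps)=(A\res\eps)^U$ for cofinally many $\eps<\delta_M$. Now apply (S1).
\end{proof}

We will add a support function by countable approximations. Let $Z$ be the set of triples $(s,t,e)\in S\times U\times 2$ with $|s|=|t|$. The height of such a triple is $|s|$, and $(s,t,e)\res\alpha=(s\res\alpha,t\res\alpha,e)$. A subset of $Z$ is \emph{closed} if it contains each triple of limit height of which it contains cofinally many proper restrictions. It is \emph{consistent} if it never contains both $(s,t,0)$ and $(s,t,1)$.

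In this section, a \emph{club} is a club subset of $[H_{\omega_3}]^\omega$ consisting of models $N\prec H_{\omega_3}$ with $S,\cT,\eta\in N$. For such an $N$, let $\chi_N$ be the set of triples $(s,t,e)$ of height $\delta_N$ such that $s$ has a support $A$ over $N$, and $e=1$ exactly when $t\in A^U$. For a club $E$, let $Y_E$ be the closure of $\bigcup_{N\in E}\chi_N$.

\begin{defn}
The poset $\cP=\cP(S,\cT,\eta)$ consists of all $p=(\alpha_p,\chi_p,Y_p)$ such that:
\begin{enumerate}
\item $\alpha_p<\omega_1$, and $\chi_p$ is a closed consistent set of triples of height at most $\alpha_p$;
\item $Y_p=Y_E$ for some club $E$.
\end{enumerate}
We let $q\leq p$ if $\alpha_q\geq\alpha_p$, the triples in $\chi_q$ of height at most $\alpha_p$ are exactly those in $\chi_p$, $\chi_q\setminus\chi_p\subset Y_p$, and $Y_q\subset Y_p$.
\end{defn}

Since $|Z|=\aleph_1$, we have $|\cP|\leq 2^{\aleph_1}$.

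\begin{lem}\label{P lemma}
The poset $\cP$ has the isomorphism property and keeps $\cT$ free. If $R$ is a derived tree and $X$ is an $\omega_1$-tree, then $\cP\times R$ forces that every cofinal branch of $X$ is in $\V[\dot c]$. In particular, $\cP$ adds no cofinal branch to $X$.
\end{lem}

\begin{proof}
Let $M$ be suitable and $\delta=\delta_M$. Fix a regular $\mu$ with $H_\mu\in M$, so large that $H_\mu$ contains $\cP$, all clubs, and all the dense sets and nice names considered below.

Let $K$ be a finite set of triples of height $\delta$, and let $E\in M$ be a club. Define $\Sigma(K,E)$ to be the set of models $N\prec H_{\omega_3}$ with $\delta_N<\delta$ for which there is an $x\in N$ such that
\begin{equation}\label{sigma}
z\res\delta_{N'}\notin\chi_{N'}\quad\text{whenever } z\in K,\ x\in N'\in E\text{ and }\delta_{N'}\leq\delta_N.
\end{equation}
Call $K$ \emph{avoidable} if, for some club $E\in M$, the set $\Sigma(K,E)$ meets every club which belongs to $M$. The empty set is avoidable.

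\medskip\noindent\emph{Claim 1.} Let $K$ be avoidable, $s\in S_\delta$, $t\in U_\delta$, and $z_e=(s,t,e)$. Then $K\cup\{z_0\}$ or $K\cup\{z_1\}$ is avoidable.
\smallskip

Let $E$ show that $K$ is avoidable. Suppose first that every club in $M$ contains an $N\in\Sigma(K,E)$ with $z_0\res\delta_N\in\chi_N$. Consider such an $N$, with $x$ as in \eqref{sigma}. The node $s\res\delta_N$ has a support $A$ over $N$, given by an exact name $y\in N$, and $t\res\delta_N\notin A^U$. Choose $\beta<\delta_N$ with $t\res\beta\notin(A\res\beta)^U$. By Lemma \ref{supports}, the parameter $(x,y,\beta)$ shows that $N\in\Sigma(K\cup\{z_1\},E)$. So $K\cup\{z_1\}$ is avoidable.

Otherwise, some club $E'\in M$ contains no such $N$. Let $N\in\Sigma(K,E)$, with $x$ as in \eqref{sigma}. If $x\in N'\in E\cap E'$ and $\delta_{N'}\leq\delta_N$, then the same $x$ shows that $N'\in\Sigma(K,E)$. Hence $z_0\res\delta_{N'}\notin\chi_{N'}$. Thus $\Sigma(K,E)\subset\Sigma(K\cup\{z_0\},E\cap E')$, and $K\cup\{z_0\}$ is avoidable.

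\medskip\noindent\emph{Claim 2.} Let $K$ be avoidable, $p\in\cP\cap M$ and $a\in H_\mu\cap M$. There are a model $M'\prec H_\mu$ in $M$ containing $a,p,\cP$, and a condition $p^+\leq p$ in $M'$, such that for every $q\leq p^+$ in $M'$, the set $\chi_q\setminus\chi_p$ contains no restriction of a member of $K$.
\smallskip

Let $E$ show that $K$ is avoidable, and let $E_p\in M$ be a club with $Y_p=Y_{E_p}$. The traces on $H_{\omega_3}$ of the models $M'\prec H_\mu$ containing $a,p,\cP,\eta,E,E_p$ include a club which belongs to $M$. So one of these traces is in $\Sigma(K,E)$. Once $\delta_{M'}<\delta$ is fixed, this statement about $M'$ refers to $K$ only through the restrictions of its members to $\delta_{M'}$. These are in $M$, so we may take $M'\in M$.

Let $x\in M'$ be as in \eqref{sigma}. Put $E^+=\{N\in E\cap E_p:x\in N\}$ and $p^+=(\alpha_p,\chi_p,Y_{E^+})$. By \eqref{sigma}, $Y_{E^+}$ contains no restriction of a member of $K$ to a height below $\delta_{M'}$. This proves the claim.
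\medskip

Now let $p_0\in\cP\cap M$. By Claim 1, there is an increasing sequence of avoidable sets $K_n$ whose union contains $(s,t,0)$ or $(s,t,1)$ for each $(s,t)\in S_\delta\times U_\delta$. We build a descending sequence of conditions $p_n\in M$ such that $\chi_{p_{n+1}}\setminus\chi_{p_n}$ contains no restriction of a member of $K_n$. We also meet the following countably many requirements, where $R\in M$ is a derived tree and $A\in R$ has height $\delta$.
\begin{itemize}
\item[(a)] If $D\in M$ is dense in $\cP\times R$, then $(p_n,A\res\gamma)\in D$ for some $n$ and some $\gamma<\delta$.
\item[(b)] If $X\in M$ is an $\omega_1$-tree, $y\in X_\delta$, and $\dot b\in M$ is a nice $\cP\times R$-name for a cofinal branch of $X$, then some $(p_n,A)$ forces that $\dot b\in\V[\dot c]$ or $\dot b\res\delta\neq y$.
\end{itemize}

At step $n$, apply Claim 2 to $K_n$, $p_n$ and those parameters of the $n$th requirement which lie in $M$. Any $p_{n+1}\leq p^+$ in $M'$ is then permitted. For (a), the set of $r\in R$ such that $(q,r)\in D$ for some $q\leq p^+$ is dense and belongs to $M'$. Apply Fact \ref{generic} to $M'$ and $A\res\delta_{M'}$, and choose $q$ in $M'$.

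For (b), consider those $r\in R$ such that either $(p^+,r)\Vdash\dot b\in\V[\dot c]$, or there are $q^0,q^1\leq p^+$ for which $(q^0,r)$ and $(q^1,r)$ force incomparable initial segments of $\dot b$. This set is dense, because if no extension of $r$ satisfies the second alternative then $r$ satisfies the first. So it contains a restriction of $A$ lying in $M'$. In the first case let $p_{n+1}=p^+$. In the second, take $q^0,q^1\in M'$ and choose one whose segment is not below $y$.

By (a), $\sup_n\alpha_{p_n}=\delta$. Let $\chi$ be the closure of $\bigcup_n\chi_{p_n}$. Its new triples have height $\delta$, and none is in $\bigcup_nK_n$. So $\chi$ is consistent. Choose a club $E$ with $Y_E\subset\bigcap_nY_{p_n}$. Since each $Y_{p_n}$ is closed, $\bar p=(\delta,\chi,Y_E)$ is a lower bound for the sequence. By (a) for the trivial derived tree, $\bar p$ is $(M,\cP)$-generic.

Suppose $\pi:M\to M^*$ is as in the isomorphism property. Then $\pi(p_n)=(\alpha_{p_n},\chi_{p_n},\pi(Y_{p_n}))$ is a condition, and the closed set $\pi(Y_{p_n})$ agrees with $Y_{p_n}$ below height $\delta$. After shrinking $E$, the condition $\bar p$ is therefore below every $\pi(p_n)$ as well. It forces that the two sequences generate $\dot G\cap M$ and $\dot G\cap M^*$. This gives the isomorphism property.

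If $M$ contains a name for a maximal antichain of a derived tree $R\in M$, then by (a), $\bar p$ forces that every node of $R$ of height $\delta$ extends a member of it. So $\cT$ remains free. Finally, suppose $(p_0,r)\in M$ forces that $\dot b\in M$ is a cofinal branch of $X$ outside $\V[\dot c]$. Take $A$ of height $\delta$ extending $r$. By (b), $(\bar p,A)$ forces $\dot b\res\delta\notin X_\delta$, a contradiction.
\end{proof}

\begin{cor}\label{add sigma}
The poset $\cP$ forces that there is a support function.
\end{cor}

\begin{proof}
Let $G$ be generic and $\chi=\bigcup_{p\in G}\chi_p$. Put $s\in\dom(\sigma)$ if for each $t\in U_{|s|}$ there is an $e$ with $(s,t,e)\in\chi$, and then let $\sigma(s)=\{t:(s,t,1)\in\chi\}$. Since $\chi$ is closed and consistent, (S1) holds.

Suppose $Y_p=Y_E$, $N\in E$ and $\delta_N>\alpha_p$. Then $(\delta_N,\chi_p\cup\chi_N,Y_p)$ extends $p$. So for each $x\in H_{\omega_3}^{\V}$, there are ground model $N$ containing $x$, with $\delta_N$ arbitrarily large, such that $\chi_N\subset\chi$.

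Let $(F,\dot b)$ be exact in $\V[G]$, let $c$ be $R_F$-generic over $\V[G]$, and let $b$ be the value of $\dot b$. By Lemma \ref{P lemma}, $b\in\V[c]$. By exactness, $b$ is not in the extension of $\V$ by a proper subset of the branches. So for some $\beta$, it is the value of a name $(c\res\beta,\dot b')$ which is exact in $\V$. If $N$ contains this name, then $c\res\delta_N$ is the support of $b\res\delta_N$ over $N$. If also $\chi_N\subset\chi$, then $\sigma(b\res\delta_N)=(c\res\delta_N)^U$. This proves (S2).
\end{proof}

\section{Universal Trees}\label{embedding section}

We keep $\cT,\eta,U,S$ as in the previous section, and assume that $\sigma$ is a support function. A finite set of pairs in $S_\eps\times U_\eps$ is \emph{acyclic} if it can be listed without repetition as $\langle(s_i,t_i):i<n\rangle$ so that, whenever $s_i\in\dom(\sigma)$,
\begin{equation}\label{acyclic}
\sigma(s_i)\subset\{t_j:j<n\}\quad\text{implies}\quad\sigma(s_i)\subset\{t_j:j<i\}.
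\end{equation}

\begin{defn}\label{Q def}
The poset $\cQ=\cQ(S,U,\sigma)$ consists of all $q=(f_q,N_q)$ such that the following hold.
\begin{enumerate}
\item $f_q$ is a finite subset of $S\times U$ containing $(\emptyset,\emptyset)$, and $N_q$ is a finite set of nonzero countable limit ordinals.
\item There is a strictly increasing continuous $h:\omega_1\to\omega_1$ which fixes each member of $N_q$ and satisfies
\[
|t\wedge t'|=h(|s\wedge s'|)\quad\text{for all }(s,t),(s',t')\in f_q.
\]
We call $h$ a \emph{witness} for $q$.
\item For each $\eps\in N_q$, the set
\[
q[\eps]=\{(s\res\eps,t\res\eps):(s,t)\in f_q,\ |s|\geq\eps\}
\]
is acyclic.
\end{enumerate}
We let $q\leq p$ if $f_p\subset f_q$ and $N_p\subset N_q$.
\end{defn}

The two pairs in (2) may be equal, so $|t|=h(|s|)$ for $(s,t)\in f_q$. Clause (2) also implies that $f_q$ and the sets $q[\eps]$, for $\eps\in N_q$, are injective functions.

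Let $W(q)$ be the union of $\range(f_q)$ with all finite sets of the form $\sigma(x)$, where $x\in\dom(q[\eps])$ and $\eps\in N_q$. A node of $U$ is \emph{fresh} for $q$ if it is not an initial segment of any member of $W(q)$. Since $W(q)$ is finite, all but finitely many immediate successors of any node are fresh. Extensions of fresh nodes are fresh.

Given a witness $h$ and $s\in S$, choose $(x,y)\in f_q$ with $|s\wedge x|$ maximal, and put
\[
z(q,h,s)=y\res h(|s\wedge x|).
\]
If $t$ equals $z(q,h,s)$ or extends a fresh immediate successor of it, then
\begin{equation}\label{meet}
|t\wedge y'|=h(|s\wedge x'|)\quad\text{for all }(x',y')\in f_q.
\end{equation}
Indeed, both sides are equal to $h(\min\{|s\wedge x|,|x\wedge x'|\})$.

\begin{lem}\label{density}
For each $s\in S$, the conditions $q$ with $s\in\dom(f_q)$ are dense. Moreover, $\cQ$ adds an isomorphism from $S$ onto a downward closed subtree of $U\res C$, for some club $C\subset\omega_1^{\V}$.
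\end{lem}

\begin{proof}
Let $h$ be a witness for $q$ and let $z=z(q,h,s)$. If $s$ is an initial segment of a member of $\dom(f_q)$, add the pair $(s,z)$. Then $h$ is still a witness, and no $q[\eps]$ changes.

Otherwise, choose a fresh immediate successor of $z$ which, in addition, is not an initial segment of a member of any finite set $\sigma(s\res\eps)$ with $\eps\in N_q$. Extend it to a node $t$ of height $h(|s|)$, and add $(s,t)$. By \eqref{meet}, $h$ is still a witness. Suppose $(s\res\eps,t\res\eps)$ is a new pair at some $\eps\in N_q$. Then $\eps>|z|$, so $t\res\eps$ belongs to no finite $\sigma(x)$ with $x\in\dom(q[\eps])\cup\{s\res\eps\}$. Listing the new pair last gives \eqref{acyclic}.

Let $f$ be the union of the $f_q$ over a generic filter. Then $H(|s|)=|f(s)|$ defines a strictly increasing function, and $|f(s)\wedge f(s')|=H(|s\wedge s'|)$. By the first paragraph, if $(s,t)\in f_q$ and $\xi<|s|$, we can add $(s\res\xi,t\res h(\xi))$ to $q$. Since witnesses are continuous, genericity makes $H$ continuous. So $f$ and $C=\range(H)$ are as required.
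\end{proof}

The next three lemmas share the following setting. Let $M$ be suitable, let $\delta=\delta_M$, and let $q\in\cQ$ with $\delta\in N_q$. List $q[\delta]$ as $\langle(s_i,t_i):i<n\rangle$ so that \eqref{acyclic} holds. Let $B$ be a tuple of height $\delta$ whose indices lie in $M\setminus\{\eta\}$, and put
\[
A=B\cup\{(\eta,t_i):i<n\}.
\]
We also write $A=(B,t_0,\dots,t_{n-1})$. Let $I$ be the set of $i<n$ such that $A$ computes $s_i$ over $M$.

If $i\in I$, then the support of $s_i$ is a subset of $A$. By Lemma \ref{correct}, its part in $U$ is $\sigma(s_i)$. So \eqref{acyclic} shows that $(B,t_0,\dots,t_{i-1})$ already computes $s_i$. Fix a name $\dot b_i\in M$ which shows this. If $s_i\in\dom(\sigma)$ and $\sigma(s_i)\not\subset\{t_j:j<n\}$, fix $u_i\in\sigma(s_i)\setminus\{t_j:j<n\}$.

By (S1), all sufficiently large $\beta<\delta$ have the following properties. Fix such a $\beta$.
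\begin{itemize}
\item[(B1)] $N_q\cap\delta\subset\beta$, and each node of height below $\delta$ which occurs in $f_q$ has height below $\beta$.
\item[(B2)] Restriction to $\beta$ is injective on $A$, on the set of the $s_i$, and on the set of all the $t_i$ and $u_i$. Each $\dot b_i$ can be regarded as a name for $R=R_{A\res\beta}$.
\item[(B3)] If $\beta\leq\eps<\delta$ and $s_i\res\eps\in\dom(\sigma)$, then $s_i\in\dom(\sigma)$. Moreover, if $t$ is one of the $t_j$ or $u_j$, then $t\in\sigma(s_i)$ if and only if $t\res\eps\in\sigma(s_i\res\eps)$.
\end{itemize}
For $v\in R$, let $v_i$ denote the node of $v^U$ above $t_i\res\beta$. The name $\dot b_i$ depends only on the coordinates coming from $B$ and the coordinates $j<i$.

Fix a witness $h$ for $q$. By elementarity, there is a strictly increasing continuous $g:\omega_1\to\omega_1$ in $M$ which agrees with $h$ on $N_q\cap\delta$ and on all the ordinals $|s\wedge s'|<\delta$ with $s,s'\in\dom(f_q)$. A \emph{copy} is a pair $(q',\delta')$ such that:
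\begin{itemize}
\item $q'\in\cQ$, $\beta<\delta'\in N_{q'}$, $g(\delta')=\delta'$, and $N_{q'}\cap\delta'=N_q\cap\delta$;
\item $\{(s,t)\in f_{q'}:|s|<\delta'\}=\{(s,t)\in f_q:|s|<\delta\}$;
\item $q'[\delta']=\{(s_i',t_i'):i<n\}$, where $s_i'\res(\beta+1)=s_i\res(\beta+1)$ and $t_i'\res\beta=t_i\res\beta$.
\end{itemize}
The set of copies belongs to $M$, and $(q,\delta)$ is a copy. In a copy, the meets of height below $\delta'$ have height below $\beta$, and are the same as the corresponding meets in $q$.

For $\rho<\omega_1$, let $g_\rho(\xi)=g(\xi)$ if $\xi\leq\beta$, and $g_\rho(\xi)=\rho+g(\xi)$ if $\xi>\beta$. This function is strictly increasing and continuous. If $(q',\delta')$ is a copy with $\delta'\geq\rho\cdot\omega$, then $g_\rho(\delta')=\delta'$. Consequently
\begin{equation}\label{shift}
q'\text{ has a witness which agrees with }g_\rho\text{ up to }\delta'.
\end{equation}

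\begin{lem}\label{amalgam}
Let $(q',\delta')\in M$ be a copy, and let $h'\in M$ be a witness for $q'$. Suppose that for each $i<n$:
\begin{itemize}
\item[(i)] $|t_i\wedge y|=h'(|s_i\wedge x|)$ whenever $(x,y)\in f_{q'}$ and $s_i'\subset x$;
\item[(ii)] for each $\eps\in N_{q'}\setminus\delta'$, the node $t_i\res\eps$ is in $\range(q'[\eps])$ or is fresh for $q'$.
\end{itemize}
Then $p=(f_q\cup f_{q'},N_q\cup N_{q'})$ is a condition.
\end{lem}

\begin{proof}
Since $h'\in M$, we have $h'(\delta)=\delta$. Consider the function which agrees with $h'$ below $\delta$ and with $h$ from $\delta$ on. It gives the right value for two pairs from $f_{q'}$, and also for two pairs from $f_q$, since their meets below $\delta$ occur in $q'$. Take a pair from $f_q$ above $(s_i,t_i)$ and a pair from $f_{q'}$ above $(s_j',t_j')$. If $i=j$ we use (i). If $i\neq j$, the meets are $s_i'\wedge s_j'$ and $t_i'\wedge t_j'$, which occur in $q'$. So $p$ has a witness.

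For $\eps\in N_q$ we have $p[\eps]=q[\eps]$. Let $\eps\in N_{q'}\setminus\delta'$. List $p[\eps]$ by taking first the pairs of $q'[\eps]$, in an order satisfying \eqref{acyclic}, and then the remaining pairs $(s_i\res\eps,t_i\res\eps)$, in the order of $i$. Since $p[\eps]$ is injective, (ii) shows that the second entries of these remaining pairs are fresh for $q'$.

Suppose $x\in\dom(q'[\eps])$ and $\sigma(x)\subset\range(p[\eps])$. Then $\sigma(x)$ is finite, so it contains no fresh node. Hence $\sigma(x)\subset\range(q'[\eps])$, and all its members are listed before the pair containing $x$.

Now suppose $(s_i\res\eps,t_i\res\eps)$ is one of the remaining pairs, and $\sigma(s_i\res\eps)\subset\range(p[\eps])$. By (B3), $s_i\in\dom(\sigma)$. Each member of $\range(p[\eps])$ extends some $t_j\res\beta$. So by (B2) and (B3), $u_i$ cannot be defined. Therefore $\sigma(s_i)\subset\{t_j:j<i\}$. By (B3) again, $\sigma(s_i\res\eps)$ contains no $t_j\res\eps$ with $j\geq i$. So its members are all listed earlier.
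\end{proof}

\begin{lem}\label{Q proper}
The poset $\cQ$ has the isomorphism property and keeps the family $\langle T^\zeta:\zeta\in J\setminus\{\eta\}\rangle$ free.
\end{lem}

\begin{proof}
Let $M$ be suitable, let $\delta=\delta_M$, and let $R_0\in M$ be a derived tree not involving the index $\eta$. We prove the following.
\begin{itemize}
\item[$(*)$] Suppose $D\subset\cQ\times R_0$ is in $M$, $(q,r)\in D$, $\delta\in N_q$, and $r$ has height at least $\delta$. Then there is $(q',r')\in D\cap M$ such that $q'$ is compatible with $q$ and $r$ extends $r'$.
\end{itemize}

This suffices. Each $p\in\cQ\cap M$ has a witness in $M$, so $(f_p,N_p\cup\{\delta\})$ is a condition. By $(*)$ for trivial $R_0$, this condition is $(M,\cQ)$-generic. So $\cQ$ is proper, and $\cQ\subset H_{\omega_1}$ gives the isomorphism property. Given a name in $M$ for a maximal antichain of $R_0$, apply $(*)$ to the dense open set of $(q,r)$ such that $q$ forces $r$ to extend a member of it. We see that $(f_p,N_p\cup\{\delta\})$ forces every node of height $\delta$ to extend a member of the antichain. So the antichain is countable.

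To prove $(*)$, use the setting above with $B=r\res\delta$ and with $\beta$ above the root of $R_0$. Call $(q',\delta',r')$ a \emph{candidate} if $(q',\delta')$ is a copy, $(q',r')\in D$, and $r'$ is an extension of $r\res\beta$ of height at least $\delta'$. Let $\cX\in M$ be the set of the sequences
\[
\big((r'\res\delta',t_0',\dots,t_{n-1}'),\ \langle s_i':i\in n\setminus I\rangle\big)
\]
arising from candidates. Since $(q,\delta,r)$ is a candidate, Lemma \ref{avoid} gives $\gamma<\delta$ and nodes $x_i\in M$ incomparable with $s_i$, for $i\notin I$. Increase $\gamma$ so that $A\res\gamma$ decides $\dot b_i\res(\beta+1)$ for all $i\in I$. For $i\notin I$, let $s_i^*=s_i\res|x_i|$. This node is in $M$. It extends $s_i\res(\beta+1)$, because $x_i$ is compatible with $s_i\res(\beta+1)$ but not with $s_i$.

Let $v\in R$ extend $A\res\gamma$, and let $\rho$ be its height. We construct an extension $v^*$ of $v$. Choose a candidate $(q',\delta',r')$ with $\delta'\geq\rho\cdot\omega$ whose sequence in $\cX$ extends $v$ and the $x_i$. Let $h'$ be a witness as in \eqref{shift}. Choose $\alpha$ above $N_{q'}$ and above all heights occurring in $f_{q'}$ and $r'$, such that every node of $R$ of height $\alpha$ decides every $\dot b_i\res\alpha$. This is possible by Fact \ref{generic}. Extend $r'$ to $r^*\in R_0$ of height $\alpha$.

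We choose $t_i^*\in U_\alpha$ above $v_i$ by recursion on $i<n$. If $i\in I$, then $(r^*,t_0^*,\dots,t_{i-1}^*)$ already decides $\dot b_i\res\alpha$, and we call the value $s_i^*$. If $i\notin I$, then $s_i^*$ was defined above. In both cases $s_i^*$ extends $s_i'\res(\beta+1)$. Hence $z_i=z(q',h',s_i^*)$ is an initial segment of a member of $\range(f_{q'})$ extending $t_i'$, and $|z_i|\geq h'(\beta+1)\geq\rho$. It follows that $v_i\subset z_i$. Let $t_i^*\in U_\alpha$ extend an immediate successor of $z_i$ which is fresh for $q'$. Finally, put $v^*=(r^*,t_0^*,\dots,t_{n-1}^*)$.

The set of all $v^*$ which can be obtained in this way is dense above $A\res\gamma$, and it is defined from parameters in $M$. By Fact \ref{generic}, it contains a proper restriction of $A$. By elementarity, the objects used to construct this $v^*$ can be taken in $M$. Then $r$ extends $r'$, and $t_i^*\subset t_i$ and $s_i^*\subset s_i$ for every $i<n$.

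Let $(x,y)\in f_{q'}$ with $s_i'\subset x$. The node $s_i^*$ is not an initial segment of $x$: for $i\in I$ it is too long, and for $i\notin I$ it is incomparable with $x_i\subset x$. So $s_i\wedge x=s_i^*\wedge x$, and \eqref{meet} gives clause (i) of Lemma \ref{amalgam}. For clause (ii), note that $t_i\res\eps$ is in $\range(q'[\eps])$ if $\eps\leq|z_i|$, and is fresh otherwise. So $q'$ is compatible with $q$.
\end{proof}

So far $S$ has been an arbitrary $\omega_1$-tree. This changes in the next lemma.

\begin{lem}\label{Q branch}
If $S$ and $T$ are Aronszajn trees, then $\cQ$ adds no cofinal branch to $T$.
\end{lem}

\begin{proof}
Suppose $p$ forces that $\dot d$ is a cofinal branch of $T$. Take a suitable $M$, let $\delta=\delta_M$, and find $q\leq p$ with $\delta\in N_q$ which decides $\dot d\res\delta$. Use the setting above with $B$ empty, and denote the decided value by $s_n\in T_\delta$. If $A$ computes $s_n$ over $M$, add $n$ to $I$ and fix a corresponding name $\dot b_n\in M$. We take $\beta$ so large that this is also an $R$-name.

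Now call a copy $(q',\delta')$ a \emph{candidate} if $q'$ forces $\dot d\res\delta'=s_n'$ for some $s_n'\in T_{\delta'}$, and $(t_0',\dots,t_{n-1}')$ forces $\dot b_i\res\delta'=s_i'$ for every $i\in I$. Then $(q,\delta)$ is a candidate. Apply Lemma \ref{avoid} to the set of the sequences
\[
\big((t_0',\dots,t_{n-1}'),\ \langle s_i':i\in(n+1)\setminus I\rangle\big)
\]
arising from candidates. We obtain $\gamma$ and the nodes $x_i$ for $i\notin I$. Again we may assume that $A\res\gamma$ decides each $\dot b_i\res(\beta+1)$. For $i\notin I$, put $\beta_i=|x_i\wedge s_i|<\delta$.

Let $v\in R$ extend $A\res\gamma$, and let $\rho$ be its height. We build two extensions $v^0,v^1$ of $v$ in stages $i\leq n$, allowing their coordinates to have different heights. At the start of stage $i$, no coordinate $j\geq i$ has been changed.

If $i\in I$, then $\dot b_i$ depends only on the coordinates $j<i$. It is forced to lie outside $\V$, since $S$ and $T$ are Aronszajn. So we can extend these coordinates of $v^0$ and $v^1$ to force incomparable initial segments of $\dot b_i$. Let $\beta_i$ be the height of the meet of these segments. Now suppose $i<n$, whether or not $i\in I$. Then $\beta_i>\beta$, so $g_\rho(\beta_i)\geq\rho$. Extend $v_i$ to incomparable nodes $v_i^0,v_i^1$ whose meet has height $g_\rho(\beta_i)$. This ends stage $i$.

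After the last stage, extend all coordinates to a common height. Choose a candidate $(q',\delta')$ whose sequence extends $v^0$ and the $x_i$, with $\delta'$ above $\rho\cdot\omega$ and above all the heights used so far. Let $h'$ be a witness as in \eqref{shift}. Let $v^*$ consist of immediate successors of the $v_i^1$ which are fresh for $q'$.

As in the previous proof, some $v^*$ obtained in this way, from objects in $M$, is a restriction of $A$. Then for every $i\leq n$, the nodes $s_i$ and $s_i'$ are incomparable, with meet of height $\beta_i$. For $i<n$, the nodes $t_i$ and $t_i'$ are incomparable, with meet of height $h'(\beta_i)$, and $t_i\res\delta'$ is fresh for $q'$. By Lemma \ref{amalgam}, $q$ and $q'$ are compatible. But they force the incomparable nodes $s_n$ and $s_n'$ to be initial segments of $\dot d$.
\end{proof}

We can now iterate.

\begin{prop}\label{iterate}
Assume $\mathrm{GCH}$. Suppose $T$ is an Aronszajn tree and $\langle T^\zeta:\zeta<\omega_2\rangle$ is a free family of downward closed subtrees of $T$. Let $\mathcal C$ denote either the class of Aronszajn trees or the class of $\omega_1$-trees. Then there is a proper $\aleph_2$-c.c.\ forcing extension in which $T\in\mathcal C$, and every member of $\mathcal C$ is isomorphic to a downward closed subtree of $T\res C$ for some club $C$.
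\end{prop}

\begin{proof}
We define a countable support iteration $\langle\cP_\eta:\eta\leq\omega_2\rangle$ such that $\cP_\eta$ forces that $\cT_\eta=\langle T^\zeta:\eta\leq\zeta<\omega_2\rangle$ is free. At stage $\eta$, a bookkeeping function provides a name for a tree $S$. If $S\in\mathcal C$, we force with $\cP(S,\cT_\eta,\eta)$ and then with $\cQ(S,T^\eta,\sigma)$, where $\sigma$ is given by Corollary \ref{add sigma}. Otherwise we force trivially.

By Lemmas \ref{P lemma} and \ref{Q proper}, these posets have the isomorphism property and keep $\cT_{\eta+1}$ free. Theorem \ref{iteration}(3), applied to each derived tree, gives freeness at limit stages. By Theorem \ref{iteration}(1) and (2), the iteration is proper and has the $\aleph_2$-c.c. In particular $T$ remains an $\omega_1$-tree. If $\mathcal C$ is the class of Aronszajn trees, then $S$ and $T$ are still Aronszajn after the first half of each stage, by Lemma \ref{P lemma}. So Lemmas \ref{Q branch} and \ref{limit} show by induction that $T$ remains Aronszajn throughout.

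The iterands have size at most $2^{\aleph_1}$. By the chain condition and induction, each $\cP_\eta$ has a dense subset of size at most $\aleph_2$ and forces $2^{\aleph_1}=\aleph_2$. The chain condition also shows that every member of $\mathcal C$ in the final model appears at some stage below $\omega_2$. It belongs to $\mathcal C$ at all later stages. So the bookkeeping can be arranged to treat each of these trees, and Lemma \ref{density} provides the isomorphisms.
\end{proof}

It remains to produce the hypothesis of the proposition. We use a variant of the usual countably closed forcings for adding a Suslin tree or a Kurepa tree.

\begin{proof}[Proof of Theorems \ref{main} and \ref{kurepa}]
Start with $\mathbf L$, where $\mathrm{GCH}$ holds and there is a Kurepa tree. A condition $p$ in $\cK$ consists of an ordinal $\alpha_p<\omega_1$ and a sequence $\langle T_p^\zeta:\zeta\in a_p\rangle$ such that:
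\begin{itemize}
\item $a_p$ is a nonempty countable subset of $\omega_2$;
\item each $T_p^\zeta$ is a countable tree of height $\alpha_p+1$, in which each node $t$ of height below $\alpha_p$ has an extension of height $\alpha_p$ and has all the successors $t^\frown\langle k\rangle$, $k<\omega$.
\end{itemize}
Put $T_p=\bigcup_{\zeta\in a_p}T_p^\zeta$. We let $q\leq p$ if $\alpha_q\geq\alpha_p$, $a_q\supset a_p$, $T_q\cap\omega^{\leq\alpha_p}=T_p$, and $T_q^\zeta\cap\omega^{\leq\alpha_p}=T_p^\zeta$ for all $\zeta\in a_p$.

The poset $\cK$ is countably closed. To find a lower bound, take unions, and if there is no top level then add to each tree one cofinal branch through each of its nodes. Heights can be increased arbitrarily, and a new index can be added by duplicating one of the trees. Two conditions with the same $T_p$ are compatible if they agree on their common indices. So $\cK$ has the $\aleph_2$-c.c.\ by $\CH$ and the $\Delta$-system lemma. As $|\cK|=\aleph_2$, it preserves cardinals and $\mathrm{GCH}$. It adds normal $\omega_1$-trees $T^\zeta$, for $\zeta<\omega_2$, whose union $T$ is an $\omega_1$-tree.

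We check that this family is free and that $T$ is Aronszajn. Let $M$ be suitable and $\delta=\delta_M$. Below a given condition in $M$, take a descending sequence in $\cK\cap M$ meeting all dense sets in $M$. It decides $T^\zeta\res\delta$ for $\zeta\in M\cap\omega_2$. It decides $\dot b\res\delta$ for each name $\dot b\in M$ for a member of $\omega^{\omega_1}$. For each name $\dot D\in M$ for a dense open subset of a derived tree $R_F$, it decides the part of $\dot D$ below height $\delta$, and this part is dense in $R_F\res\delta$.

For each $\zeta\in M\cap\omega_2$ and each node of $T^\zeta\res\delta$, we build a cofinal branch of $T^\zeta\res\delta$ through that node. We do this in $\omega$ steps, extending finitely many of the branches at each step. We arrange that each branch differs from each $\dot b\res\delta$. We also arrange, for each $F$ and $\dot D$ as above, that any choice of these branches, one through each point of $F$, meets the decided part of $\dot D$. There are countably many requirements, and each can be met in one step. Placing the branches at level $\delta$ gives a lower bound for the sequence. It forces that no $\dot b\res\delta$ is in $T$, and that each $\dot D$ contains all nodes of height $\delta$ of its derived tree. Hence $T$ is Aronszajn and the family is free.

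Proposition \ref{iterate} for the class of Aronszajn trees now gives Theorem \ref{main}. For Theorem \ref{kurepa}, apply it to the class of $\omega_1$-trees. Cardinals are preserved, so a Kurepa tree of $\mathbf L$ is Kurepa in the final model. It embeds into $T$, and therefore $T$ is Kurepa.
\end{proof}

\section{Concluding remarks}\label{remarks}

We end with two limitations. The universal wide tree of \cite{Kiv} admits embeddings which preserve levels. This is impossible when the levels are countable.

\begin{prop}\label{levels}
For every $\omega_1$-tree $T$ there is an Aronszajn tree which has no level preserving embedding into $T$.
\end{prop}

\begin{proof}
By closing $T$ under appending strings of zeros, we may assume that every node has extensions at all higher levels. We first choose surjections $e_\alpha:\omega\to T_\alpha$ with infinite fibers such that, for $\alpha<\beta$, we have $e_\alpha(n)\subset e_\beta(n)$ for all but finitely many $n$. To define $e_\beta$ for $\beta>0$, let $\langle\alpha_k:k<\omega\rangle$ be nondecreasing and cofinal in $\beta$, and let $\langle y_k:k<\omega\rangle$ list each member of $T_\beta$ infinitely often. Choose increasing $n_k$ such that $e_{\alpha_k}(n_k)\subset y_k$, and $e_{\alpha_j}(n)\subset e_{\alpha_k}(n)$ whenever $j<k$ and $n\geq n_k$. Put $e_\beta(n_k)=y_k$, let $e_\beta(n)$ extend $e_{\alpha_k}(n)$ for $n_k<n<n_{k+1}$, and choose the values below $n_0$ arbitrarily.

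For $\alpha>0$, let $X_\alpha$ be the countable set of maps from $\omega$ to $T_{\alpha+1}$ which differ finitely from $e_{\alpha+1}$. Order these maps by coordinatewise extension and add a root. The result is an abstract $\omega_1$-tree $X$, which need not have unique limits. By recursion on levels, build an $\omega_1$-tree $S'$ with unique limits and a level and order preserving surjection $\pi:S'\to X$ such that, whenever $\pi(s)<x$, at least two extensions of $s$ are mapped to $x$. At a limit level, for each such pair $(s,x)$ there are continuum many branches through $s$ which project onto the predecessors of $x$. So we can assign two branches to each pair without repetitions. Let $S$ be the levelwise product of $S'$ with an Aronszajn tree. Then $S$ is Aronszajn, and $\pi$ induces a surjection from $S$ onto $X$, which we also call $\pi$.

Suppose $f:S\to T$ is a level preserving embedding. For $\alpha>0$ choose $s_\alpha\in S_\alpha$ with $\pi(s_\alpha)=e_{\alpha+1}$, and $n_\alpha$ with $f(s_\alpha)\subset e_{\alpha+1}(n_\alpha)$. Since $S$ is Aronszajn, there are incomparable $s_\alpha,s_\beta$ with $n_\alpha=n_\beta=n$ and $\xi=|s_\alpha\wedge s_\beta|>0$. The node $\pi(s_\alpha\wedge s_\beta)(n)$ has height $\xi+1$ and is an initial segment of both $f(s_\alpha)$ and $f(s_\beta)$. So $f$ identifies the distinct nodes $s_\alpha\res(\xi+1)$ and $s_\beta\res(\xi+1)$, a contradiction.
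\end{proof}

The second limitation makes precise the self-prediction mentioned in the introduction. It adapts Kurepa's argument \cite{Kur} that the tree of chains of a tree has no weak embedding into that tree. A \emph{club guessing sequence} on $\omega_1$ assigns to each countable limit ordinal a cofinal subset of type $\omega$, so that every club almost contains one of these sets.

\begin{prop}\label{guessing}
\leavevmode
\begin{enumerate}
\item If there is a club guessing sequence on $\omega_1$, then no Aronszajn tree is universal for weak embeddings.
\item If $\CH$ holds, then no $\aleph_2$-Aronszajn tree is universal for weak embeddings.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda=\omega$ in (1) and $\lambda=\omega_1$ in (2), and let $T$ be a $\lambda^+$-Aronszajn tree. For each $\delta<\lambda^+$ of cofinality $\lambda$, list $T_\delta$ as $\langle t^\delta_i:i<\lambda\rangle$, and fix an increasing continuous sequence $\langle\delta_k:k<\lambda\rangle$ cofinal in $\delta$, with $\delta_0=0$. In (1), let these sequences guess clubs, and let $\mathcal H$ consist of one surjection from $\omega$ onto $\omega$ with infinite fibers. In (2), let $\mathcal H$ be a countable family of maps from $\omega_1$ to $\omega_1$ such that every uncountable set is mapped onto $\omega_1$ by one of them. Sierpi\'nski \cite{Sier} showed that $\CH$ provides such a family.

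For $h\in\mathcal H$, define a sequence $s_{\delta,h}$ of length $\delta$ by
\[
s_{\delta,h}(\xi)=(k,\ t^\delta_{h(k)}\res\xi)\qquad\text{for }\delta_k\leq\xi<\delta_{k+1}.
\]
Let $S$ be the tree of initial segments of these sequences. A proper initial segment of length $\alpha$ is determined by fewer than $\lambda$ ordinals and nodes of height at most $\alpha$. Since $\lambda^{<\lambda}=\lambda$, the levels of $S$ have size at most $\lambda$. Along a cofinal branch of $S$ the first entry would be eventually constant, and from then on the second entries would form a cofinal chain in $T$. So $S$ is $\lambda^+$-Aronszajn.

Suppose $f:S\to T$ is a weak embedding. Replacing $f(s)$ by $f(s)\res|s|$, we may assume that it preserves levels. For $w\in S$ and $k<\lambda$, consider the extensions $s$ of $w$ such that $s(\xi)=(k,f(s\res\xi))$ whenever $|w|\leq\xi<|s|$. They form a chain, so their heights are bounded. Let $D\subset\lambda^+$ be a club of ordinals $\alpha$ such that these bounds are below $\alpha$ for all $k<\lambda$ and all $w$ of height below $\alpha$.

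Let $L_\delta=\{k:D\cap(\delta_k,\delta_{k+1}]\neq\emptyset\}$. If $f(s_{\delta,h})=t^\delta_{h(k)}$, then $s_{\delta,h}\res\delta_{k+1}$ lies in the chain determined by $s_{\delta,h}\res\delta_k$ and $k$. Hence $k\notin L_\delta$. It follows that no $h\in\mathcal H$ maps any $L_\delta$ onto $\lambda$. But in (1), some $L_\delta$ is cofinite. In (2), $L_\delta$ is uncountable whenever $\delta$ is a limit of members of $D$ of cofinality $\omega_1$. In both cases this contradicts the choice of $\mathcal H$.
\end{proof}

Club guessing sequences are preserved by c.c.c.\ forcing, so no c.c.c.\ extension of $\mathbf L$ has a universal Aronszajn tree. Part (2) shows that a positive answer to the $\aleph_2$ case of the question in \cite{BKMV} requires the failure of $\CH$, and we leave that case open. Our embedding forcing adds reals, and we do not know whether $\CH$ is consistent with an Aronszajn tree which is universal for weak embeddings.

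\end{document}
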